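\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\fa{\mathfrak{a}}
\def\cV{\mathcal{V}}
\def\cR{\mathcal{R}}
\def\wU{\widetilde{U}}
\def\one{\mathbf{1}}

\title{Wu's Correction for Dilute Bose Gases:\\ an Upper Bound for Hard Spheres and General Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the ground state energy density of a dilute Bose gas from above by the Lee-Huang-Yang-Wu expansion, with a remainder of order $\rho^3$. The repulsive interaction may have a hard core, need not be radial, and may have a tail with finite second moment. The proof deforms it into a smooth radial potential at fixed scattering length.
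\end{abstract}

\section{Introduction}

According to Lee-Huang-Yang \cite{LHY}, who built on Bogoliubov's theory \cite{B}, and to Wu \cite{Wu}, Hugenholtz-Pines \cite{HP} and Sawada \cite{Sa}, a Bose gas with density $\rho$ and scattering length $\fa$ should have the ground state energy density
\begin{equation}\label{eq:wu}
e_{\rm Wu}(\rho)=4\pi\fa\rho^2\Big(1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)\Big),
\end{equation}
up to a remainder of order $\rho^3$, as $\rho\to0$. The remainder is not expected to be determined by $\fa$ alone.

The first term in \eqref{eq:wu} was justified by Dyson \cite{Dy} and Lieb-Yngvason \cite{LY}. For the second term, the lower bound is due to Fournais-Solovej \cite{FS1,FS2}. The upper bound is due to Yau-Yin \cite{YY} and, for a larger class of integrable potentials, to \cite{BCS}. Hard cores were reached only recently, by Basti, Brooks, Cenatiempo, Olgiati and Schlein, first for hard spheres \cite{BBCOS1} and then for all even repulsive potentials with compact support \cite{BBCOS2}. Their relative error is $(\rho\fa^3)^{1/2+\delta}$ with a small $\delta>0$, which hides the logarithm. The third term was derived in the Gross-Pitaevskii regime in \cite{COSS} and, as an upper bound in the thermodynamic limit, by Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS}. Both works require radial, compactly supported potentials that are at least square integrable. Non-radial integrable potentials with tails were studied in \cite{RT}, to second order and in the Gross-Pitaevskii regime.

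In this paper we prove the third order upper bound for all potentials of \cite{BBCOS2}, including hard spheres, and also for potentials of infinite range.

Let $V:\bR^3\to[0,\infty]$ be measurable and even, and suppose that
\begin{equation}\label{eq:tail}
\int_{|x|>r_0}|x|\,V(x)\,dx<\infty
\end{equation}
for some $r_0>0$. On the torus $\Lambda=[-L/2,L/2]^3$, the ground state energy of $N$ bosons is
\[
E_{N,L}(V)=\inf_\Psi\int_{\Lambda^N}\Big(\sum_{j=1}^N|\nabla_{x_j}\Psi|^2+\sum_{i<j}V(x_i-x_j)|\Psi|^2\Big).
\]
Here $\Psi\in H^1(\Lambda^N)$ is normalized and permutation symmetric, and $x_i-x_j$ is represented in $\Lambda$. The scattering length $\fa=\fa(V)$ is given by
\begin{equation}\label{eq:a}
8\pi\fa(V)=\inf\Big\{\int_{\bR^3}\big(2|\nabla f|^2+V|f|^2\big):\ f-1\in\dot H^1(\bR^3)\Big\}.
\end{equation}
We set
\[
e(\rho)=\limsup_{N,L\to\infty,\ N/L^3=\rho}\frac{E_{N,L}(V)}{L^3},\qquad
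\tau(\rho)=\int_{|x|>r_0}V(x)\min\{1,\rho|x|^2\}\,dx .
\]

\begin{theorem}\label{thm:main}
Let $V:\bR^3\to[0,\infty]$ be measurable and even, satisfy \eqref{eq:tail} and have scattering length $\fa>0$. Then there is $C>0$ such that, for all small $\rho>0$,
\[
e(\rho)\le e_{\rm Wu}(\rho)+C\rho^3+C\rho^2\tau(\rho).
\]
In particular, if $V$ has compact support, or more generally if $\int_{|x|>r_0}|x|^2V<\infty$, then
\begin{equation}\label{eq:main}
e(\rho)\le4\pi\fa\rho^2\Big(1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+C\rho\fa^3\Big).
\end{equation}
\end{theorem}

The logarithmic term is negative, so \eqref{eq:main} implies the bound of \cite{BBCOS2} with no error term at all. Under \eqref{eq:tail} alone, dominated convergence gives $\tau(\rho)=o(\rho^{1/2})$, and the Lee-Huang-Yang upper bound still follows. We do not prove a lower bound matching \eqref{eq:main}; to our knowledge, none is known in the thermodynamic limit for any potential.

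Theorem \ref{thm:main} is a consequence of the following comparison, which holds in finite volume.

\begin{theorem}\label{thm:comp}
Let $V$ be as in Theorem \ref{thm:main}. There are a radial $0\le W\in C_c^\infty(\bR^3)$ with $\fa(W)=\fa$ and constants $C,\rho_*>0$ such that
\[
E_{N,L}(V)\le E_{N,L}(W)+C\rho^2\big(\rho+\tau(\rho)\big)L^3
\]
whenever $\rho=N/L^3\le\rho_*$ and $\rho L^2\ge1$.
\end{theorem}

To $W$ we apply the following known result. It is the only many-body theorem that we use without proof.

\begin{theorem}[{\cite[Theorem 1]{BOSS}}]\label{thm:boss}
Let $0\le W\in L^2(\bR^3)$ be radial and compactly supported, with scattering length $\fa>0$. Let $e^{\rm D}_W(\rho)$ be its ground state energy density in the thermodynamic limit with Dirichlet boundary conditions. Then there is $C>0$ such that $e^{\rm D}_W(\rho)\le e_{\rm Wu}(\rho)+C\rho^3$ for all small $\rho>0$.
\end{theorem}

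Using \cite{BCS} instead, Theorem \ref{thm:comp} gives a new proof of the main results of \cite{BBCOS1,BBCOS2}.

Unlike these works, we construct no approximate ground state. We interpolate linearly between scattering solutions, which keeps the scattering length fixed, and we differentiate the exact ground state energy. The main observation is that the pair density, divided by the square of the scattering solution, is almost subharmonic. When the scattering solution is mollified, this bounds the derivative of the energy from below by $-C\rho^3L^3$, however hard the potential is.

Several ingredients have antecedents. Trading a hard potential for a soft one is the idea behind the lower bounds in \cite{Dy,LY}. We also borrow the nearest neighbour trial function of \cite{Dy} and the decomposition into cells of \cite{LY}. Differential inequalities for reduced densities, obtained by removing particles, go back to \cite{HO}. For bounded radial potentials, removal energies and the free heat kernel are used to bound pair counts in \cite[Section 2]{OAI}.

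\section{The interpolating potentials}

Let $\Gamma(x)=1/(8\pi|x|)$, and fix a radial $0\le m\in C_c^\infty(B_1)$ with $\int m=1$. Here $B_r$ is the ball of radius $r$ around the origin.

We first choose the unit of length. Replacing $V$ by $R^2V(R\,\cdot)$ and $L$ by $L/R$ multiplies $E_{N,L}$ by $R^2$, $\fa$ by $1/R$ and $\rho L^2$ by $R$. If $R\ge\max\{1,r_0\}$, the new value of $\tau(\rho)$, computed with $r_0=1$, is at most the old one. Taking $R$ large, we may therefore assume in the proof of Theorem \ref{thm:comp} that
\begin{equation}\label{eq:norm}
r_0=1,\qquad \fa\le\varepsilon_0,\qquad\int_{|x|>1}|x|\,V\le\fa,
\end{equation}
where $\varepsilon_0$ is a small absolute constant. From now on, $C_0$ denotes absolute constants, while $c,C>0$ may depend on $\fa$, but on nothing else. We always assume that $\rho L^2\ge1$ and that $\rho$ is below a threshold depending only on $\fa$. In particular, $N\ge L\ge\rho^{-1/2}$ are large. The comparison potential is
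\begin{equation}\label{eq:W}
W=\frac{8\pi\fa\,m}{1-8\pi\fa\,\Gamma*m}.
\end{equation}

\begin{lemma}\label{lm:scat}
Let $U\ge0$ be bounded, even and compactly supported. The minimizer $f$ defining $\fa(U)$ is even and lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$. With $g=Uf$, we have
\[
0<\inf f,\quad f\le1,\qquad 2\Delta f=g,\qquad f=1-\Gamma*g,\qquad\int g=8\pi\fa(U).
\]
Conversely, if $g\ge0$ is bounded, even and compactly supported and $f=1-\Gamma*g>0$, then $f$ is the minimizer for $U=g/f$. Finally, for every bounded even $U\ge0$ and $r>0$,
\begin{equation}\label{eq:subadd}
\fa(U)\le\fa(U\one_{B_r})+\frac1{8\pi}\int_{|x|>r}U .
\end{equation}
\end{lemma}

\begin{proof}
The functional in \eqref{eq:a} is strictly convex. Its minimizer is thus the unique solution of $2\Delta f=Uf$ with $f-1\in\dot H^1$. This gives evenness, the formula for $f$ and the converse statement. Truncation gives $0\le f\le1$. Elliptic regularity, Harnack's inequality and $f\to1$ at infinity give $f\in W^{2,p}_{\rm loc}$ and $\inf f>0$. Testing the equation with $1-f$ shows that the minimum equals $\int g$. For \eqref{eq:subadd}, use the minimizer for $U\one_{B_r}$ as a trial function.
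\end{proof}

In particular $\fa(W)=\fa$. We call a potential $U\ge0$ \emph{admissible} if it is bounded, even, supported in $B_{L/8}$ and satisfies
\begin{equation}\label{eq:adm}
\fa/2\le\fa(U)\le\fa,\qquad\int_{|x|>2}|x|\,U\le5\fa .
\end{equation}
No restriction is placed on the size of $\|U\|_\infty$.

For a large $\lambda$, let $U_0=\min\{V,\lambda\}\one_{B_{L/10}}$, with minimizer $f_0$ and scattering length $\fa'$. We set
\[
g_0=U_0f_0,\qquad g_1=m*g_0,\qquad g_2=8\pi\fa'm,
\]
and we define $g_s$ by linear interpolation for $s\in[0,1]$ and for $s\in[1,2]$. Then we put
\[
f_s=1-\Gamma*g_s,\qquad U_s=g_s/f_s .
\]

\begin{lemma}\label{lm:path}
For $\lambda$ large enough, all $U_s$ are admissible, with $\fa(U_s)=\fa'$. Moreover, $f_s\ge1/2$ for $s\in[1,2]$, and $U_2\le W$.
\end{lemma}

\begin{proof}
By weak compactness in $\dot H^1$ and Fatou's lemma, $\fa(\min\{V,\lambda\})\uparrow\fa$ as $\lambda\to\infty$. Once this quantity exceeds $3\fa/4$, \eqref{eq:subadd} and \eqref{eq:norm} give $\fa\ge\fa'\ge\fa(U_0\one_{B_1})\ge\fa/2$. For $s\in[1,2]$ we have $g_s=m*\nu_s$, with a measure $\nu_s\ge0$ of mass $8\pi\fa'$. Hence $1-f_s\le C_0\fa\le1/2$ for these $s$, and $f_s>0$ for all $s\in[0,2]$. Since $\int g_s=8\pi\fa'$, Lemma \ref{lm:scat} gives $\fa(U_s)=\fa'$.

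The number $U_s(x)$ is a weighted mean of two of the numbers $U_0(x),U_1(x),U_2(x)$. All three vanish for $|x|>L/10+1$. For $|x|>2$ they obey $U_0\le V$, $U_1\le2m*(V\one_{|\cdot|>1})$ and $U_2=0$. With \eqref{eq:norm}, this proves \eqref{eq:adm}. Lastly, \eqref{eq:W} is increasing in $\fa$, so $U_2\le W$.
\end{proof}

We identify functions on the torus with periodic functions, and write $\wU\ge U$ for the periodization of an admissible $U$. Let
\[
H_n=\sum_{j=1}^n-\Delta_{x_j}+\sum_{i<j\le n}\wU(x_i-x_j)
\]
act on all of $L^2(\Lambda^n)$. Since $U$ is bounded, the ground state of $H_n$ is unique, strictly positive and in $W^{2,p}$ for all $p<\infty$. It is therefore symmetric and translation invariant, and its energy is $E_n:=E_{n,L}(U)$. Let $\Phi$ be the normalized positive ground state of $H_N$. For $X=(x_1,\dots,x_k)$, we define
\[
\phi_k(X)=\sqrt{\frac{N!}{(N-k)!}}\;\Phi(X,\cdot)\in L^2(\Lambda^{N-k}),\qquad\rho^{(k)}(X)=\|\phi_k(X)\|^2 .
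\]
We abbreviate $\rho^{(2)}(x)=\rho^{(2)}(x,0)$, so that $\rho^{(2)}(x_1,x_2)=\rho^{(2)}(x_1-x_2)$.

Theorem \ref{thm:comp} rests on three propositions, proved in Sections \ref{sec:corr}, \ref{sec:first} and \ref{sec:second}.

\begin{proposition}\label{prop:corr}
Let $U$ be admissible, with minimizer $f$. Then $\rho^{(k)}\le C\rho^k$ for $1\le k\le5$. Moreover, almost everywhere on $\bR^3$,
\begin{equation}\label{eq:key}
\rho^{(2)}\le C\rho^2f,\qquad\nabla\cdot\Big(f^2\,\nabla\frac{\rho^{(2)}}{f^2}\Big)\ge-C\rho\,\rho^{(2)} .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:first}
We have $E_{N,L}(U_0)\le E_{N,L}(U_1)+C\rho^3L^3$.
\end{proposition}

\begin{proposition}\label{prop:second}
We have $|E_{N,L}(U_1)-E_{N,L}(U_2)|\le C\rho^2(\rho+\tau(\rho))L^3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We use the ground state for $U_0$ as a trial state for $\min\{V,\lambda\}$. Since $\rho^{(2)}\le C\rho^2$, and since $\rho|x|^2\ge1/100$ for $|x|\ge L/10$, we find
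\[
E_{N,L}(\min\{V,\lambda\})\le E_{N,L}(U_0)+C\rho^2\tau(\rho)L^3 .
\]
Propositions \ref{prop:first} and \ref{prop:second}, together with $U_2\le W$, give
\[
E_{N,L}(\min\{V,\lambda\})\le E_{N,L}(W)+C\rho^2(\rho+\tau(\rho))L^3,
\]
uniformly in $\lambda$. Now let $\lambda\to\infty$ at fixed $N,L$. The ground states stay bounded in $H^1(\Lambda^N)$. By Rellich's theorem and Fatou's lemma, the left side converges to $E_{N,L}(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho'>\rho$. For large $L$, a cube of volume $N/\rho'$ fits into $\Lambda$ with a margin wider than the range of $W$. Its Dirichlet ground state is a trial state on the torus, so $\limsup E_{N,L}(W)/L^3\le e_W^{\rm D}(\rho')$. We apply Theorem \ref{thm:boss}, let $\rho'\downarrow\rho$ and conclude with Theorem \ref{thm:comp}. If $\int_{|x|>r_0}|x|^2V<\infty$, then $\tau(\rho)\le C\rho$, which gives \eqref{eq:main}.
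\end{proof}

\section{Correlation functions of the ground state}\label{sec:corr}

In this section we prove Proposition \ref{prop:corr}. Throughout, $U$ is admissible.

\begin{lemma}\label{lm:mu}
For $2\le n\le N$, we have $0\le E_n-E_{n-1}\le C\rho$.
\end{lemma}

\begin{proof}
The lower bound follows from $U\ge0$. Let $\Phi'$ be the normalized ground state of $H_{n-1}$. Let $\chi:\Lambda\to[0,1]$ vanish on $B_2$, equal $1$ outside $B_3$ and satisfy $|\nabla\chi|\le1$. With $G=\min_{j<n}\chi(x_n-x_j)$, the eigenvalue equation for $\Phi'$ gives
\[
\langle G\Phi',(H_n-E_{n-1})G\Phi'\rangle=\int_{\Lambda^n}\Phi'^2\Big(\sum_{i\le n}|\nabla_{x_i}G|^2+G^2\sum_{j<n}\wU(x_n-x_j)\Big).
\]
Almost everywhere, $\sum_i|\nabla_{x_i}G|^2\le2\sum_{j<n}|\nabla\chi(x_n-x_j)|^2$. Integrating first over $x_n$, we bound the right side by $N(2|B_3|+\int_{|x|>2}U)\le CN$. On the other hand, $\|G\Phi'\|^2\ge L^3-N|B_3|\ge L^3/2$.
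\end{proof}

\begin{lemma}\label{lm:cell}
Let $Q$ be a cube of side $\ell\ge4$, and $Q^*$ the concentric cube of side $2\ell$. For $z\in Q$ and real $u\in H^1(Q^*)$,
\[
\int_{Q^*}\big(|\nabla u|^2+U(x-z)u^2\big)\,dx\ge c\,\ell^{-3}\int_{Q^*}u^2 .
\]
\end{lemma}

\begin{proof}
Let $\bar u$ be the mean of $u$. We extend $u-\bar u$ to $v\in H^1(\bR^3)$ with $\|\nabla v\|_2\le C_0\|\nabla u\|_{L^2(Q^*)}$; the constant is independent of $\ell$ by scaling. By \eqref{eq:subadd} and \eqref{eq:adm}, $\fa(U\one_{B_2})\ge\fa/3$. Since $z+B_2\subset Q^*$, the definition \eqref{eq:a} gives
\[
\frac{8\pi\fa}{3}\,\bar u^2\le2\|\nabla v\|_2^2+\int_{Q^*}U(x-z)u^2\,dx .
\]
The claim follows from Poincar\'e's inequality $\int_{Q^*}u^2\le8\ell^3\bar u^2+C_0\ell^2\int_{Q^*}|\nabla u|^2$.
\end{proof}

For $k\le5$, we consider on $L^2(\Lambda^{N-k})$ the non-negative operators
\[
K=H_{N-k}-E_{N-k},\qquad\cV(x)=\sum_{j>k}\wU(x-x_j).
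\]
By Lemma \ref{lm:mu}, $\mu_k:=E_N-E_{N-k}\in[0,C\rho]$. The eigenvalue equation for $\Phi$ reads
\begin{equation}\label{eq:phik}
\Big(-\Delta_X+\sum_{i<j\le k}\wU(x_i-x_j)+K\Big)\phi_k=\mu_k\phi_k-S_k,\qquad S_k(X)=\sum_{i\le k}\cV(x_i)\phi_k(X).
\end{equation}
Taking the inner product with $\phi_k(X)$ and using $K\ge0$, we obtain, for almost every $X$,
\begin{equation}\label{eq:sub}
\frac12\Delta\rho^{(k)}\ge\|\nabla\phi_k\|^2+\langle\phi_k,S_k\rangle+\Big(\sum_{i<j\le k}\wU(x_i-x_j)-\mu_k\Big)\rho^{(k)} .
\end{equation}
We write $p_t$ for the kernel of $e^{t\Delta}$ on $\bR^d$, with $d$ clear from the context. If $v$ is bounded and $\Delta v\ge-\mu v$, then differentiation in $t$ shows that
\begin{equation}\label{eq:mean}
v\le e^{\mu t}\,p_t*v .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
Let $\theta$ be the periodization of $\exp(-\sqrt{1+\rho|x|^2})$, normalized by $\int_\Lambda\theta=1$. Then $|\nabla\theta|\le\rho^{1/2}\theta$ and $|\Delta\theta|\le C_0\rho\theta$, and the periodization of $p_{1/\rho}$ is at most $C_0\theta$. We set $I_0=1$ and
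\[
I_k(y_1,\dots,y_k)=\int_{\Lambda^k}\prod_{i\le k}\theta(x_i-y_i)\,\rho^{(k)}(X)\,dX .
\]
By \eqref{eq:sub} and \eqref{eq:mean} with $t=1/\rho$, we have $\rho^{(k)}\le CI_k$. To prove $\rho^{(k)}\le C\rho^k$, it is thus enough to show that
\begin{equation}\label{eq:ind}
I_k(y_1,\dots,y_k)\le C\rho\,I_{k-1}(y_2,\dots,y_k).
\end{equation}
Integrating \eqref{eq:sub} against the weight, we find
\begin{equation}\label{eq:cacc}
\frac{N!}{(N-k)!}\int_{\Lambda^N}\prod_{i\le k}\theta(x_i-y_i)\,\big(|\nabla_{x_1}\Phi|^2+\cV(x_1)\Phi^2\big)\le C\rho\,I_k .
\end{equation}

We divide $\Lambda$ into cubes $Q$ of side $\ell\in[\frac\delta2\rho^{-1/3},\delta\rho^{-1/3}]$, with $\delta>0$ to be fixed. For small $\rho$, we have $4\le\ell\le\rho^{-1/2}/2$. The cubes $Q^*$ have bounded overlap, and $\theta(\cdot-y_1)$ varies by a bounded factor on each of them. For fixed $x_2,\dots,x_N$, we apply Lemma \ref{lm:cell} in the variable $x_1$ to every $Q$ that contains one of $x_{k+1},\dots,x_N$. This bounds the left side of \eqref{eq:cacc} from below by $c\,\ell^{-3}(I_k-I_k')$. Here $I_k'$ is the contribution to $I_k$ of the configurations in which the cube of $x_1$ contains none of $x_{k+1},\dots,x_N$.

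To estimate $I_k'$, we symmetrize in the $N-k+1$ variables $x_1,x_{k+1},\dots,x_N$. Each cube holds at most one of these particles that is alone in it. Hence
\[
I_k'\le I_{k-1}\sum_Q\sup_Q\theta(\cdot-y_1)\le C\ell^{-3}I_{k-1}.
\]
Altogether, $c\,\ell^{-3}(I_k-C\ell^{-3}I_{k-1})\le C\rho I_k$, with constants independent of $\delta$. We fix $\delta$ so small that $C\rho\le c\,\ell^{-3}/2$ and obtain \eqref{eq:ind}.

Next, let $u(x)=\rho^{(2)}(x)^{1/2}>0$. By Cauchy-Schwarz, $\|\nabla_{x_i}\phi_2\|\ge|\nabla u(x_1-x_2)|$ for $i=1,2$. Since $\wU\ge U$, \eqref{eq:sub} implies $2\Delta u\ge(U-\mu_2)u$ on $\bR^3$. With $2\Delta f=Uf$, we compute
\begin{align*}
\nabla\cdot\Big(f^2\nabla\frac{u^2}{f^2}\Big)&=2f^2\Big|\nabla\frac uf\Big|^2+\frac{2u}f\,(f\Delta u-u\Delta f)\ge-\mu_2u^2,\\
\Delta\frac{u^2}f&=2f\Big|\nabla\frac uf\Big|^2+\frac{2u\Delta u}f-\frac{u^2\Delta f}{f^2}\ge-\mu_2\frac{u^2}f .
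\end{align*}
The first line is the second bound in \eqref{eq:key}. By the second line, \eqref{eq:mean} applies to the bounded function $v=u^2/f$. We write $v=\rho^{(2)}+(1-f)v$ and note that $p_t*(1-f)\le8\pi\fa\|p_t*\Gamma\|_\infty\le Ct^{-1/2}$. With $t=1/\rho$, we get
\[
\|v\|_\infty\le C\rho^2+C\rho^{1/2}\|v\|_\infty .
\]
For small $\rho$, this is the first bound in \eqref{eq:key}.
\end{proof}

\section{Energy along the first path}\label{sec:first}

Since $\inf f_s>0$, the map $s\mapsto U_s\in L^\infty$ is smooth on $[0,1]$ and on $[1,2]$. The ground state energy is a simple eigenvalue, so the Hellmann-Feynman formula applies. Denoting $s$-derivatives by a dot, we have $f_s^2\dot U_s=f_s\dot g_s-g_s\dot f_s$. Therefore
\begin{equation}\label{eq:HF}
\frac d{ds}E_{N,L}(U_s)=\frac{L^3}2\int_{\bR^3}\big(f_s\dot g_s-g_s\dot f_s\big)\,\frac{\rho_s^{(2)}}{f_s^2}\,dx,
\end{equation}
where $\rho^{(2)}_s$ is the pair density of the ground state for $U_s$.

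\begin{proof}[Proof of Proposition \ref{prop:first}]
For $s\in(0,1)$, we have $\dot f_s=(\Gamma-m*\Gamma)*g_0$. By Newton's theorem, $0\le\Gamma-m*\Gamma\le\Gamma\one_{B_1}$. Thus $\dot f_s$ is non-negative and compactly supported, with $\int\dot f_s\le2\pi\fa$. Set $\zeta=\dot f_s/f_s\ge0$. Since $g_s=2\Delta f_s$, we have
\[
f_s\dot g_s-g_s\dot f_s=2\,\nabla\cdot(f_s^2\nabla\zeta).
\]
We integrate by parts twice in \eqref{eq:HF} and use both bounds in \eqref{eq:key}:
\[
\frac1{L^3}\frac d{ds}E_{N,L}(U_s)=\int\zeta\,\nabla\cdot\Big(f_s^2\nabla\frac{\rho_s^{(2)}}{f_s^2}\Big)\ge-C\rho\int\dot f_s\,\frac{\rho_s^{(2)}}{f_s}\ge-C\rho^3 .
\]
Integration over $s\in(0,1)$ completes the proof.
\end{proof}

If $V$ is radial and compactly supported, then $U_1$ is already smooth and radial, and it does not depend on $L$ for large $L$. The next section handles the lack of symmetry and the tail of a general $V$.

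\section{Energy along the second path}\label{sec:second}

For $s\in(1,2)$, the function $\dot f_s$ has no sign and in general no compact support. On the other hand, $U_s$ is now smooth and weak, which allows us to show that $\rho^{(2)}_s/f_s^2$ is almost constant.

We fix $s\in(1,2)$ and drop it from the notation. Thus $U=g/f\in C_c^\infty(B_{L/8})$ with $g=m*\nu$, where $\nu\ge0$ has mass at most $8\pi\fa$. By Lemma \ref{lm:path},
\begin{equation}\label{eq:soft}
1/2\le f\le1,\qquad\|U\|_\infty+\int(1+|x|)\,U\le C .
\end{equation}

\begin{proposition}\label{prop:flat}
For $|x|\le L/8$, we have
\[
\Big|\frac{\rho^{(2)}(x)}{f(x)^2}-\frac{\rho^{(2)}(0)}{f(0)^2}\Big|\le C\rho^2\min\{1,\rho(1+|x|)^2\}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Since $f=1-\Gamma*g$ and $\dot f=-\Gamma*\dot g$, we have $\int(f\dot g-g\dot f)=\int\dot g=0$. We may thus subtract $\rho^{(2)}(0)/f(0)^2$ from the last factor in \eqref{eq:HF}. Moreover, $|f\dot g-g\dot f|\le2(g_1+g_2)$. Recalling that $g_1=m*g_0$, $g_0\le V$ and $\int g_0\le8\pi\fa$, we conclude from Proposition \ref{prop:flat} that
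\[
\Big|\frac d{ds}E_{N,L}(U_s)\Big|\le C\rho^2L^3\int(g_1+g_2)\min\{1,\rho(1+|x|)^2\}\,dx\le C\rho^2(\rho+\tau(\rho))L^3 .\qedhere
\]
\end{proof}

To prove Proposition \ref{prop:flat}, we need a periodic version of $f$. Fix a radial $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. On the torus, we define
\[
F(x)=1-\chi(x/L)(1-f(x)),\quad b=\frac{\nabla F}F,\quad\epsilon=\frac{(-2\Delta+\wU)F}F,\quad w=(-2\Delta+\rho)^{-1}\wU .
\]
Then $F$ is even, $1/2\le F\le1$, and $F=f$ on $B_{L/4}$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lm:kernels}
Let $\alpha_t=(1+t)^{-1/2}+\rho^{1/2}$. We have $|\epsilon|\le C\rho^{3/2}$, $0\le w\le C$ and, for $t>0$,
\[
p_t*|b|\le C_0\fa\,\alpha_t^2,\qquad p_t*\wU\le C\alpha_t^3,\qquad p_t*(1-F+w)\le C\alpha_t .
\]
\end{lemma}

On functions of $x_i-x_j$, convolution with $p_t$ in $\bR^{3k}$ acts as convolution with $p_{2t}$ in $\bR^3$, so the same bounds apply. We will also use that, for $j=0,1,2$,
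\begin{equation}\label{eq:gauss}
(1+|X|/\sqrt t\,)\,|\nabla^jp_t(X)|\le C_0\,t^{-j/2}p_{2t}(X).
\end{equation}
Below, $k\in\{2,3\}$. In equations for functions of $X=(x_1,\dots,x_k)$, the functions $F,b,\epsilon$ are evaluated at $x_1-x_2$, unless another argument is shown. Norms and inner products refer to $L^2(\Lambda^{N-k})$.

\begin{lemma}\label{lm:source}
For $j=0,1,2$, $t>0$ and all $X$,
\[
\big\|\big(\nabla^jp_t*(S_k/F)\big)(X)\big\|\le Ct^{-j/2}\rho^{(k+1)/2}\big((1+t)^{-3/4}+\rho^{1/2}\big).
\]
\end{lemma}

\begin{proof}
As a function on $\Lambda^N$, $S_k$ is non-negative. By \eqref{eq:gauss} and $F\ge1/2$, it is therefore enough to bound the norm of $p_{2t}*(\cV(x_i)\phi_k)$, for each $i\le k$. Separating the diagonal terms in the product $\cV(y_i)\cV(y_i')$, we find
\begin{align*}
\langle\cV(y_i)&\phi_k(Y),\cV(y_i')\phi_k(Y')\rangle\\
={}&\int_\Lambda\wU(y_i-z)\wU(y_i'-z)\,\langle\phi_{k+1}(Y,z),\phi_{k+1}(Y',z)\rangle\,dz\\
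&+\int_{\Lambda^2}\wU(y_i-z)\wU(y_i'-z')\,\langle\phi_{k+2}(Y,z,z'),\phi_{k+2}(Y',z,z')\rangle\,dz\,dz'\\
\le{}&C\rho^{k+1}(U*\wU)(y_i-y_i')+C\rho^{k+2},
\end{align*}
by Proposition \ref{prop:corr}. We integrate against $p_{2t}(X-Y)p_{2t}(X-Y')$. By Lemma \ref{lm:kernels}, the squared norm is at most $C\rho^{k+1}(\alpha_t^3+\rho)$, as claimed.
\end{proof}

Next, we divide out the collisions of the first two particles. We set $\eta_2=0$,
\[
\eta_3=\big(-\Delta_X+\wU(x_1-x_2)+K+\rho\big)^{-1}\big(\wU(x_1-x_3)+\wU(x_2-x_3)\big)\phi_3,
\]
and $\psi_k=(\phi_k+\eta_k)/F$. By elliptic regularity, these are smooth functions on $\Lambda^N$. We write the resolvent as the time integral of the semigroup. The kernel of $\exp(t\Delta_X-t\wU(x_1-x_2))$ lies between $0$ and the free heat kernel, and $\|e^{-tK}\|\le1$. Hence
\begin{equation}\label{eq:eta}
\|\eta_3(X)\|\le C\rho^{3/2}\big(w(x_1-x_3)+w(x_2-x_3)\big).
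\end{equation}
In particular, $\|\psi_k(X)\|\le C\rho^{k/2}$. With $D=\nabla_{x_1}-\nabla_{x_2}$, equation \eqref{eq:phik} becomes
\begin{equation}\label{eq:R}
(-\Delta_X+K+\rho)\psi_k=\cR_k:=2b\cdot D\psi_k-\frac{S_k}F+(\mu_k+\rho)\frac{\phi_k}F-\epsilon\psi_k,
\end{equation}
and therefore
\begin{equation}\label{eq:duh}
\psi_k(X)=\int_0^\infty e^{-t(K+\rho)}(p_t*\cR_k)(X)\,dt .
\end{equation}

\begin{lemma}\label{lm:grad}
For all $X$, we have $\|\nabla\psi_k(X)\|+\|K^{1/2}\psi_k(X)\|\le C\rho^{(k+1)/2}$.
\end{lemma}

\begin{proof}
Let $M$ be the supremum of the left side, which is finite by smoothness. The last two terms in \eqref{eq:R} have norm at most $C\rho^{k/2+1}$. We apply $\nabla$ or $K^{1/2}$ to \eqref{eq:duh}, and use \eqref{eq:gauss}, the bound $\|K^{1/2}e^{-tK}\|\le t^{-1/2}$ and Lemmas \ref{lm:kernels} and \ref{lm:source}. This gives
\begin{align*}
M&\le\int_0^\infty\frac{e^{-\rho t}}{\sqrt t}\Big[C_0\fa\,\alpha_t^2M+C\rho^{(k+1)/2}\big((1+t)^{-3/4}+\rho^{1/2}\big)\Big]dt\\
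&\le C_0\fa M+C\rho^{(k+1)/2}.
\end{align*}
The claim follows if $\varepsilon_0$ in \eqref{eq:norm} is small enough.
\end{proof}

Let $\xi=\psi_2(0,0)$. We now show that the component of $S_2/F$ along $\xi$ is almost constant. Without this cancellation, we would lose a factor $|\log\rho|$.

\begin{lemma}\label{lm:sigma}
The function $\Sigma(X)=\langle\xi,S_2(X)\rangle/F(x_1-x_2)$ satisfies $|\Sigma|\le C\rho^3$. There is a constant $\Sigma_0$ such that, for $t\ge1$ and $|Y|\le\sqrt t$,
\[
(p_t*|\Sigma-\Sigma_0|)(Y)\le C\rho^3\big(t^{-1/2}+\sqrt{\rho t}\,\big).
\]
\end{lemma}

\begin{proof}
We have
\[
\langle\xi,\cV(x_1)\phi_2(X)\rangle=\frac1{F(0)}\int_{\bR^3}U(y)\,\langle\phi_3(0,0,x_1+y),\phi_3(x_1,x_2,x_1+y)\rangle\,dy,
\]
and similarly with $x_1$ and $x_2$ exchanged. This gives $|\Sigma|\le C\rho^3$. Let $\Xi=\psi_3(0,0,0)$, so that $\|\Xi\|\le C\rho^{3/2}$. By \eqref{eq:eta} and Lemma \ref{lm:grad}, for all $Z=(z_1,z_2,z_3)\in\bR^9$,
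\[
\|\phi_3(Z)-F(z_1-z_2)\,\Xi\|\le C\rho^{3/2}\big(w(z_1-z_3)+w(z_2-z_3)+\rho^{1/2}|Z|\big).
\]
We use this with $Z=(0,0,x_1+y)$ and, by the symmetry of $\phi_3$, with $Z=(x_1,x_1+y,x_2)$. The inner product under the integral thus equals $F(0)F(y)\|\Xi\|^2$, up to an error bounded by
\[
C\rho^3\big(w(x_1+y)+w(x_1-x_2)+w(x_1+y-x_2)+\rho^{1/2}(|X|+|y|)\big).
\]
Replacing the factor $1/F(x_1-x_2)$ in $\Sigma$ by $1$ costs at most $C\rho^3(1-F(x_1-x_2))$. We set $\Sigma_0=2\|\Xi\|^2\int UF$ and integrate the errors against $U(y)\,p_t(Y-X)$. The claim follows from Lemma \ref{lm:kernels} and \eqref{eq:soft}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
We write $\psi=\psi_2$ and $h=\rho^{(2)}/F^2$. Then $h(x_1-x_2)=\|\psi(X)\|^2$, and so
\begin{equation}\label{eq:gradh}
\nabla h(x_1-x_2)=\langle\psi(X),D\psi(X)\rangle .
\end{equation}
Since $0\le h\le C\rho^2$, it suffices to prove that the finite quantity
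\[
M=\sup_{x\in\bR^3}\frac{|\nabla h(x)|}{1+|x|}
\]
is at most $C\rho^3$.

Fix $x\in\bR^3$, and let $X=(x,0)$ and $T=(1+|x|)^2$. By Lemma \ref{lm:grad}, replacing $\psi(X)$ by $\xi$ in the first slot of \eqref{eq:gradh} costs at most $C\rho^3|x|$. Since $\psi$ is symmetric in $x_1,x_2$, we have $D\psi(0)=0$. With \eqref{eq:duh}, we obtain
\begin{equation}\label{eq:Theta}
|\nabla h(x)|\le C\rho^3|x|+\int_0^\infty|D\Theta_t(X)-D\Theta_t(0)|\,dt,
\end{equation}
where $\Theta_t(Y)=e^{-\rho t}\langle e^{-tK}\xi,(p_t*\cR_2)(Y)\rangle$. We claim that, for $j=1,2$ and $|Y|\le\sqrt T$,
\begin{equation}\label{eq:claim}
|\nabla^j\Theta_t(Y)|\le t^{-j/2}\Big[(C_0\fa M+C\rho^3)\frac{\sqrt T+\sqrt t}{1+t}+C\rho^3\beta_t\Big],
\end{equation}
with $\beta_t=1$ for $t\le T$ and $\beta_t=t^{-1/4}+\sqrt{\rho t}\,e^{-\rho t}$ for $t>T$. To prove this, we treat the four terms in \eqref{eq:R} separately. We use that, by Lemma \ref{lm:grad},
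\begin{equation}\label{eq:xi}
\|(1-e^{-tK})\xi\|\le\sqrt t\,\|K^{1/2}\xi\|\le C\rho^{3/2}\sqrt t .
\end{equation}

For the term $2b\cdot D\psi$, we combine \eqref{eq:gradh}, \eqref{eq:xi} and Lemma \ref{lm:grad} to get
\begin{align*}
|\langle e^{-tK}\xi,D\psi(Z)\rangle|&\le|\nabla h(z_1-z_2)|+\|e^{-tK}\xi-\psi(Z)\|\,\|D\psi(Z)\|\\
&\le(2M+C\rho^3)(1+|Z|+\sqrt t\,).
\end{align*}
By \eqref{eq:gauss},
\[
|\nabla^jp_t(Y-Z)|\,(1+|Z|+\sqrt t\,)\le C_0t^{-j/2}(\sqrt T+\sqrt t\,)\,p_{2t}(Y-Z).
\]
Lemma \ref{lm:kernels} and the bound $e^{-\rho t}\alpha_t^2\le C_0/(1+t)$ now give the first term in \eqref{eq:claim}.

For the term $S_2/F$, we split $e^{-tK}\xi=\xi+(e^{-tK}-1)\xi$. By \eqref{eq:xi} and Lemma \ref{lm:source}, the second part contributes at most
\[
Ct^{-j/2}e^{-\rho t}\rho^3\big((1+t)^{-1/4}+\sqrt{\rho t}\,\big)\le Ct^{-j/2}\rho^3\beta_t .
\]
The first part contributes $e^{-\rho t}|(\nabla^jp_t*\Sigma)(Y)|$. For $t\le T$, we use $|\Sigma|\le C\rho^3$. For $t>T$, we subtract $\Sigma_0$, which is allowed because $\int\nabla^jp_t=0$, and apply Lemma \ref{lm:sigma}. In both cases, the result is at most $Ct^{-j/2}\rho^3\beta_t$.

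For the term $(\mu_2+\rho)\psi$, we move one derivative onto $\psi$. Since $\|\xi\|\le C\rho$, Lemma \ref{lm:grad} bounds its contribution by $Ct^{-j/2}\rho^3\sqrt{\rho t}\,e^{-\rho t}$. Finally, $\epsilon\psi$ contributes at most $Ct^{-j/2}\rho^{7/2}e^{-\rho t}$. Both are bounded by $Ct^{-j/2}\rho^3\beta_t$, since $T\ge1$. This proves \eqref{eq:claim}.

For $t\le T$, we bound the integrand in \eqref{eq:Theta} by \eqref{eq:claim} with $j=1$, at the points $X$ and $0$. For $t>T$, we use the mean value theorem and \eqref{eq:claim} with $j=2$. Since
\[
\int_0^T\frac{dt}{\sqrt t}\Big(\frac{\sqrt T+\sqrt t}{1+t}+1\Big)\le C_0\sqrt T,\qquad\int_T^\infty\frac{dt}t\Big(\frac{\sqrt T+\sqrt t}{1+t}+\beta_t\Big)\le C_0,
\]
we arrive at $|\nabla h(x)|\le(C_0\fa M+C\rho^3)(1+|x|)$. Hence $M\le C_0\fa M+C\rho^3$, and therefore $M\le C\rho^3$ if $\varepsilon_0$ is small enough.
\end{proof}

\appendix
\section{Heat kernel averages: proof of Lemma \ref{lm:kernels}}\label{app}

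Let $\omega=1-f=\Gamma*m*\nu$. On $\Lambda$, the function $\epsilon$ is supported in $\{|x|\ge L/4\}$. There $U=0$, $\Delta\omega=0$, $\omega\le C/L$ and $|\nabla\omega|\le C/L^2$, because $g$ is supported in $B_{L/8}$. Thus $|\epsilon|\le CL^{-3}\le C\rho^{3/2}$.

Let $d$ be the distance on the torus. We have $m*\Gamma\le C_0(1+|x|)^{-1}$ and $|m*\nabla\Gamma|\le C_0(1+|x|)^{-2}$. Together with $d(x,y)\le|x-y|$ and $1+d(x,y)\le C_0L$, this gives
\[
1-F(x)\le C_0\int\frac{d\nu(y)}{1+d(x,y)},\qquad|b(x)|\le C_0\int\frac{d\nu(y)}{(1+d(x,y))^2}.
\]
Put $r=\min\{\sqrt t,L\}$. The periodization of $p_t$ has integral one over $\Lambda$ and is bounded by $C_0r^{-3}$. Splitting the integral at $d=r$, we find, for $j=1,2$,
\[
p_t*(1+d(\cdot,y))^{-j}\le C_0\min\{1,r^{-j}\}\le C_0\alpha_t^j,
\]
where we used $L^{-1}\le\rho^{1/2}$. This proves the bounds for $b$ and $1-F$. Similarly, \eqref{eq:soft} gives $p_t*\wU\le C\min\{1,r^{-3}\}\le C\alpha_t^3$. Finally, $w=\int_0^\infty e^{-\rho t'}p_{2t'}*\wU\,dt'\ge0$, so that
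\[
p_t*w\le C\int_0^\infty e^{-\rho t'}\big((1+t+t')^{-3/2}+\rho^{3/2}\big)\,dt'\le C\alpha_t .
\]
Letting $t\to0$, we also obtain $w\le C$. \qed

\end{document}
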